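\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\CA{{\mathcal A}}
\def\CW{{\mathcal W}}
\def\la{{\langle}}
\def\ra{{\rangle}}
\def\proj{\operatorname{proj}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Dimension-free polynomial approximation]
{Dimension-Free Polynomial Approximation in Sobolev Spaces with Log-Concave Weights and on Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Jackson inequalities of every order in $L^2$, with constants independent of the
number of variables, for all strongly log-concave weights and on all convex bodies. For
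strongly log-concave weights the first order inequality holds with the sharp Gaussian constant
in every degree. If the Hessian of the potential is also bounded above, we obtain a sharp converse
and simultaneous approximation of a function and its gradient.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DX1,DX2}, Dai and Xu measured the smoothness of a function on the unit ball by viewing
it as a function of one more variable and rotating it in the planes that contain the new axis.
This led them to Jackson inequalities and to simultaneous approximation in Sobolev spaces. Here we
define a similar modulus of smoothness and study a problem outside the scope of their work. The problem is to find Jackson
inequalities whose constants do not depend on the number of variables, for weights and domains that
have neither symmetry nor product structure.

Let $d\mu=e^{-V}dx$ be a probability measure on $\RR^d$ with $V$ convex, and let $E_n(f)$ be the
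distance in $L^2(\mu)$ from $f$ to the polynomials of degree less than $n$. For the standard
Gaussian measure, Hermite expansions give $E_n(f)\le n^{-1/2}\|\nabla f\|$ in every dimension. Does this
remain true whenever $\nabla^2V\ge 1$? Does Jackson's rate $1/n$ hold with an absolute constant on
every convex body of unit diameter? Such rates govern polynomial regression in high dimension.
They enter as a hypothesis in the work of Bizeul and Klartag \cite{BK2} on Lipschitz regression
under log-concave measures, and the Gaussian case underlies the learning algorithm of \cite{KOS}.

The lowest degrees are well understood. For $n=1$ the answers are the Poincar\'e inequalities of
Brascamp and Lieb \cite{BL} and of Payne and Weinberger \cite{PW}. For $n=2$ the first question is
answered by the inequality behind the B-theorem of Cordero-Erausquelin, Fradelizi and
Maurey \cite{CFM}. As $n\to\infty$, these rates were known without dependence on $d$, as far as we are
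aware, only for product measures and for special weights with an explicit orthogonal structure; see
\cite{BK1,BK2,Lu}. The comparison theorem of E.~Milman \cite{Mi} yields subspaces that approximate
at the Gaussian rate, but they do not consist of polynomials. The recent dimension-free
results of \cite{CCLZ,EI,Ko} concern the opposite, Markov--Bernstein, inequality for Gaussian or
product measures.

We answer both questions affirmatively. If $\nabla^2V\ge\kappa>0$, then
\begin{equation}\label{intro1}
  \kappa\sum_{n=1}^\infty E_n(f)^2\le\|\nabla f\|^2,
  \qquad\text{and hence}\qquad E_n(f)\le\frac{\|\nabla f\|}{\sqrt{\kappa n}} .
\end{equation}
The first inequality is an identity when $\nabla^2V=\kappa I$. If instead the support of $\mu$ has diameter $D$, then
\begin{equation}\label{intro2}
  E_n(f)\le\frac{3D}{n}\|\nabla f\| .
\end{equation}
Both estimates extend to derivatives of any order. All our results are in $L^2$; we make no claim for other exponents.

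In the proofs we add Gaussian noise, which up to scaling amounts to rotating each variable together with a new Gaussian partner,
and we follow it by a conditional expectation.
The resulting operator was studied by Klartag and Putterman \cite{KP}, and the identities we use
for it are theirs. When the angle is near $0$ the operator detects the gradient, and when the angle is near
$\pi/2$ it detects the polynomial degree. We connect the two ends by a maximum principle. The
pattern of this argument, in which a family of norms with curvature of one sign is evaluated at
infinity, comes from the proof of the Ohsawa--Takegoshi theorem by Berndtsson and Lempert \cite{BeL}.

Section 2 collects the known facts that we need and introduces a modulus of smoothness.
Strongly log-concave weights are treated in Section 3 and convex bodies in Section 4.
Section 5 deals with higher derivatives and with indicator functions in both settings.

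In what follows $|\cdot|$ is the Euclidean norm of a vector or tensor, so that
$|\nabla^rf|^2=\sum_{i_1,\dots,i_r}|\partial_{i_1}\cdots\partial_{i_r}f|^2$. The symbol $c_r$ stands for
positive constants that depend on $r$ alone.

\section{Analysis of log-concave weights: Recent Progress}

This section fixes the notation and recalls the tools, chiefly from \cite{KP}.

\subsection{Weights, polynomials and Sobolev spaces}
We always assume that $d\mu=e^{-V}dx$ is a probability measure, where
$V:\RR^d\to(-\infty,\infty]$ is convex. We write $\nabla^2V\ge\kappa$ if $V-\kappa|x|^2/2$ is convex,
and $\nabla^2V\le\Lambda$ if $V$ is finite and $\Lambda|x|^2/2-V$ is convex. The norm and inner
product of $L^2(\mu)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. Functions are real, except in
Proposition \ref{prop:KP} and in the proofs of Theorems \ref{thm:contraction} and \ref{thm:converse}.

Let $\Pi_n$ be the space of polynomials of total degree at most $n$. Since $e^{-V}$ decays
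exponentially, polynomials are dense in $L^2(\mu)$. Let $S_n$ be the orthogonal projection onto $\Pi_n$, and
put $\proj_j=S_j-S_{j-1}$ with $S_{-1}=0$. Then $E_n(f)=\|f-S_{n-1}f\|$ and
\begin{equation}\label{eq:sumE}
  \sum_{k=1}^nE_k(f)^2=\sum_{j<n}j\|\proj_jf\|^2+nE_n(f)^2,\qquad
  \sum_{k=1}^\infty E_k(f)^2=\sum_{j=1}^\infty j\|\proj_jf\|^2 .
\end{equation}

Let $\Omega$ be the interior of $\{V<\infty\}$. The Sobolev space $\CW^r$ consists of the functions
whose weak derivatives in $\Omega$ of order at most $r$ belong to $L^2(\mu)$. Let $\CA$ be the class of
smooth functions on $\RR^d$ that grow at most polynomially, together with all their derivatives.
This class is dense in $\CW^r$. Indeed, assuming $0\in\Omega$, one cuts $f$ off at infinity, passes to $f(\lambda x)$
with $\lambda\uparrow1$, and mollifies. The dilations are uniformly bounded on $L^2(\mu)$ for $\frac12\le\lambda<1$, since
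convexity gives $V(x)\le V(x/\lambda)+V(0)-\inf V$.

The Brascamp--Lieb inequality \cite{BL} states that, if $\nabla^2V\ge\kappa>0$, then
\begin{equation}\label{eq:BL}
  \Big\|f-\int f\,d\mu\Big\|^2\le\kappa^{-1}\|\nabla f\|^2,\qquad f\in\CA .
\end{equation}

\subsection{Gaussian convolution and conditional expectation}
Let $X$ have law $\mu$, let $B_t$ be an independent standard Brownian motion in $\RR^d$, and
put $Y_t=X+B_t$. Let $\gamma_t$ be the density of $B_t$. The law $\mu_t$ of $Y_t$ has density
$e^{-V_t}:=\mu*\gamma_t$. We write $\|\cdot\|_t$ and $\la\cdot,\cdot\ra_t$ for the norm and inner
product of $L^2(\mu_t)$. If $e^{-V}=e^{-a|x|^2/2}w$ with $a\ge0$, then $e^{-V_t(y)}$ is a constant multiple of
$$
  \exp\Big(-\frac{a|y|^2}{2(1+at)}\Big)\int w\Big(\frac{y}{1+at}+\sqrt{\frac t{1+at}}\,z\Big)\gamma_1(z)\,dz .
$$
The integral is log-concave in $y$ if $w$ is log-concave, by Pr\'ekopa's theorem, and it is log-convex if $w$ is
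log-convex, by H\"older's inequality. Thus $V_t$ is convex, and
\begin{equation}\label{eq:hess}
  \nabla^2V\ge\kappa\ \Rightarrow\ \nabla^2V_t\ge\frac{\kappa}{1+\kappa t},\qquad
  \nabla^2V\le\Lambda\ \Rightarrow\ \nabla^2V_t\le\frac{\Lambda}{1+\Lambda t}.
\end{equation}

The conditional law of $X$ given $Y_t=y$ is
$d\mu_{t,y}(x)=e^{V_t(y)}\gamma_t(y-x)\,d\mu(x)$. It satisfies \eqref{eq:BL} with $\kappa=1/t$. Define
$$
  Q_tf(y):=\int f\,d\mu_{t,y},\qquad b_t(f,g):=\la Q_tf,Q_tg\ra_t .
$$
The operator $Q_t$ is an injective contraction from $L^2(\mu)$ to $L^2(\mu_t)$.

Choose $R$ with $\mu\{|x|\le R\}\ge\frac12$. Then $d\mu_{t,y}/d\mu\le2$ where $|x-y|\ge|y|+R$, and so
$$
  \int|x|^md\mu_{t,y}\le(2|y|+R)^m+2\int|x|^md\mu .
$$
Hence, for $f\in\CA$, all derivatives of $Q_tf$ and $V_t$ in $(t,y)$ grow at most polynomially in $y$, locally
uniformly in $t>0$. This justifies the differentiations and integrations by parts below. Put
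$$
  L_t:=\Delta-\nabla V_t\cdot\nabla,\qquad
  H_t(u):=\int(\nabla^2V_t\,\nabla u)\cdot\overline{\nabla u}\,d\mu_t\ge0 .
$$
For $u,v\in\CA$, integration by parts and Bochner's formula give
\begin{equation}\label{eq:bochner}
  \la L_tu,v\ra_t=-\la\nabla u,\nabla v\ra_t,\qquad \|L_tu\|_t^2=\|\nabla^2u\|_t^2+H_t(u).
\end{equation}
The next proposition is due to Klartag and Putterman \cite{KP}. We include its short proof.

\begin{prop}\label{prop:KP}
Let $f,g\in\CA$, $u=Q_tf$ and $v=Q_tg$. For $t>0$,
\begin{equation}\label{eq:KP}
  \partial_tb_t(f,g)=-\la\nabla u,\nabla v\ra_t,\qquad
  \partial_t^2b_t(f,f)=\|L_tu\|_t^2+H_t(u).
\end{equation}
In particular, $\|Q_tf\|_t^2$ is a nonincreasing log-convex function of $t$.
\end{prop}

\begin{proof}
Let $\Box=\partial_t-\frac12\Delta+\nabla V_t\cdot\nabla$. Both $e^{-V_t}$ and $ue^{-V_t}$ solve the heat
equation $\partial_t=\frac12\Delta$. It follows that $\Box u=0$, and that
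$\frac{d}{dt}\int w\,d\mu_t=\int\Box w\,d\mu_t$ for $w=w(t,y)$. Differentiating $\Box u=0$ gives
$\Box\nabla u=-\nabla^2V_t\nabla u$. By the product rule,
$$
  \Box(u\bar v)=-\nabla u\cdot\overline{\nabla v},\qquad
  \Box|\nabla u|^2=-|\nabla^2u|^2-2(\nabla^2V_t\nabla u)\cdot\overline{\nabla u}.
$$
Together with \eqref{eq:bochner}, this proves \eqref{eq:KP}. Finally, $b=b_t(f,f)$ satisfies
$(\partial_tb)^2=\la L_tu,u\ra_t^2\le b\,\partial_t^2b$.
\end{proof}

\subsection{A modulus of smoothness and its K-functional}
As in \cite[Section 4]{DX2}, we extend $f$ trivially by $\wt f(x,z):=f(x)$, now with $z\in\RR^d$. Let
$$
  R_\theta(x,z):=(x\cos\theta+z\sin\theta,\,-x\sin\theta+z\cos\theta)
$$
be the simultaneous rotation in the planes $(x_i,z_i)$. For Gaussian $\mu$ this is the rotation used by
Maurey and Pisier; see \cite{EI}. In general $R_\theta$ does not preserve $\mu\otimes\gamma_1$, so
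we compare $\wt f$ with the nearest rotated extension.

\begin{defn}
For $f\in L^2(\mu)$ and $h=\tan\theta$, $0<\theta<\pi/2$, define
$$
  \omega(f,h):=\inf_g\|\wt f-\wt g\circ R_\theta\|_{L^2(\mu\otimes\gamma_1)},\qquad
  K(f,h):=\inf_{g\in\CW^1}\big\{\|f-g\|+h\|\nabla g\|\big\},
$$
where the first infimum is over all Borel functions $g$ on $\RR^d$.
\end{defn}

Since $x\cos\theta+z\sin\theta=(x+hz)\cos\theta$, the first infimum is attained by a conditional expectation. Thus
\begin{equation}\label{eq:omega}
  \omega(f,h)^2=\EE|f(X)-Q_tf(Y_t)|^2=\|f\|^2-\|Q_tf\|_t^2,\qquad t=h^2 .
\end{equation}

\begin{prop}\label{prop:K}
For $f\in L^2(\mu)$ we have $\omega(f,h)\le K(f,h)\le\sqrt2\,\omega(f,h)$. In particular,
\begin{equation}\label{eq:small-t}
  0\le\|f\|^2-\|Q_tf\|_t^2\le t\|\nabla f\|^2,\qquad f\in\CW^1 .
\end{equation}
\end{prop}

\begin{proof}
For $f\in\CA$, apply \eqref{eq:BL} to $\mu_{t,y}$ and integrate against $d\mu_t(y)$. This gives
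\eqref{eq:small-t}, which extends to $\CW^1$ by density. As $\omega(\cdot,h)$ is a seminorm bounded by $\|\cdot\|$, we get
$\omega\le K$. For the other inequality we may assume $f\in\CA$. Let $u=Q_tf$ and
$g(x)=\int u(x+hz)\gamma_1(z)\,dz$. Bessel's inequality for $1,z_1,\dots,z_d$ gives
$$
  |g(x)-f(x)|^2+h^2|\nabla g(x)|^2\le\int|u(x+hz)-f(x)|^2\gamma_1(z)\,dz .
$$
Integrating against $\mu$ yields $\|f-g\|^2+h^2\|\nabla g\|^2\le\omega(f,h)^2$.
\end{proof}

By polarization, \eqref{eq:small-t} also shows that $b_t(f,g)\to\la f,g\ra$ as $t\to0$.

\section{Sobolev spaces and simultaneous approximation on $\RR^d$}

The inequality \eqref{eq:small-t} describes small angles. For angles near $\pi/2$, that is, for large $t$, we use
the following lemma. It is a form of the moment matching bound for Gaussian mixtures; see, for example, \cite{WY}.

\begin{lem}\label{lem:tail}
Let $X'$ be an independent copy of $X$. If $g\in L^2(\mu)$ is orthogonal to $\Pi_{n-1}$, then
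\begin{equation}\label{eq:tail}
  \|Q_tg\|_t^2\le\|g\|^2\sum_{m\ge n}\frac{\EE|X-X'|^{2m}}{m!\,t^m}.
\end{equation}
\end{lem}

\begin{proof}
We may assume $\EE e^{|X-X'|^2/t}<\infty$. By Jensen's inequality,
$e^{V_t(y)}\le\int\gamma_t(y-x)^{-1}d\mu(x)$. Moreover,
$$
  \int\frac{\gamma_t(y-x_1)\gamma_t(y-x_2)}{\gamma_t(y-x)}\,dy=e^{(x_1-x)\cdot(x_2-x)/t}.
$$
Since $\|Q_tg\|_t^2=\int|(g\mu)*\gamma_t|^2e^{V_t}dy$, it follows that
$$
  \|Q_tg\|_t^2\le\iiint g(x_1)g(x_2)\,e^{(x_1-x)\cdot(x_2-x)/t}\,d\mu(x_1)\,d\mu(x_2)\,d\mu(x).
$$
Expand the exponential. By the Cauchy--Schwarz inequality, the absolute value of the term of order $m$ has integral at most
$\|g\|^2\EE|X-X'|^{2m}/(m!\,t^m)$. This also justifies the changes in the order of integration.
The terms with $m<n$ integrate to zero by orthogonality.
\end{proof}

Our central estimate compares $Q_t$ with the operator that it would be for a Gaussian weight.

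\begin{thm}\label{thm:contraction}
Assume $\nabla^2V\ge\kappa>0$. Then, for $f\in L^2(\mu)$ and $t>0$,
\begin{equation}\label{eq:contraction}
  \|Q_tf\|_t^2\le\sum_{j=0}^\infty(1+\kappa t)^{-j}\|\proj_jf\|^2 .
\end{equation}
\end{thm}

\begin{proof}
Both sides are continuous on $L^2(\mu)$, so let $f$ be a polynomial and write $f_j=\proj_jf$.
Put $t(\tau)=(e^\tau-1)/\kappa$. Then $\dot t=\ddot t=(1+\kappa t)/\kappa$, and \eqref{eq:hess} says that
$\nabla^2V_t\ge1/\dot t$. Fix $\tau_0>0$. For $\zeta=\tau+i\sigma$ with $\tau>0$, define
$$
  F_\zeta:=\sum_je^{j(\zeta-\tau_0)/2}f_j,\qquad \Phi(\zeta):=b_{t(\tau)}(F_\zeta,F_\zeta).
$$
The function $F=F_\zeta$ is holomorphic in $\zeta$; let $F'$ be its derivative in $\zeta$. Then
$$
  (\partial_\tau^2+\partial_\sigma^2)\Phi=\dot t^2\,\partial_t^2b_t(F,F)+\ddot t\,\partial_tb_t(F,F)
     +4\dot t\operatorname{Re}\partial_tb_t(F',F)+4b_t(F',F'),
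$$
where $\partial_t$ acts on the form $b_t$ only. With $u=Q_tF$ and $v=Q_tF'$, the formulas \eqref{eq:bochner} and
\eqref{eq:KP} turn this into
$$
  (\partial_\tau^2+\partial_\sigma^2)\Phi=\|2v+\dot t\,L_tu\|_t^2+\dot t^2H_t(u)-\dot t\,\|\nabla u\|_t^2\ge0 .
$$
Thus $\Phi$ is subharmonic in the half-plane $\tau>0$.

The weight has Gaussian decay, so $\EE e^{|X-X'|^2/t}<\infty$ for large $t$. By Lemma \ref{lem:tail},
$\|Q_tf_j\|_t^2=O(t^{-j})$ as $t\to\infty$. Since $e^\tau=1+\kappa t$, the function $\Phi$ is bounded. It is also
continuous up to the line $\tau=0$, where orthogonality gives
$$
  \Phi(i\sigma)=\|F_{i\sigma}\|^2=\sum_je^{-j\tau_0}\|f_j\|^2 .
$$
By the maximum principle for bounded subharmonic functions in a half-plane, $\Phi(\tau_0)$ is at most this
constant. As $F_{\tau_0}=f$, this is \eqref{eq:contraction} for $t=t(\tau_0)$.
\end{proof}

\begin{thm}\label{thm:main}
Assume $\nabla^2V\ge\kappa>0$. For $f\in\CW^1$,
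\begin{equation}\label{eq:main}
  \kappa\sum_{n=1}^\infty E_n(f)^2=\kappa\sum_{j=1}^\infty j\|\proj_jf\|^2\le\|\nabla f\|^2 .
\end{equation}
Furthermore, for $n\in\NN$,
\begin{equation}\label{eq:jackson1}
  E_n(f)\le\frac{\|\nabla f\|}{\sqrt{\kappa n}}\quad(f\in\CW^1),\qquad
  E_n(f)\le\sqrt2\,\omega\Big(f,\frac1{\sqrt{\kappa n}}\Big)\quad(f\in L^2(\mu)).
\end{equation}
\end{thm}

\begin{proof}
By \eqref{eq:contraction} and \eqref{eq:small-t},
$$
  \sum_j\frac{1-(1+\kappa t)^{-j}}{t}\,\|\proj_jf\|^2\le\|\nabla f\|^2 .
$$
Letting $t\to0$ and using Fatou's lemma gives \eqref{eq:main}. The first inequality in \eqref{eq:jackson1} follows
because $E_n(f)$ is nonincreasing. It implies $E_n(f)\le K(f,(\kappa n)^{-1/2})$, and Proposition \ref{prop:K} then gives
the second.
\end{proof}

For $V=\kappa|x|^2/2+\text{const}$ and $f$ a Hermite polynomial of degree $n$, equality holds in
\eqref{eq:main} and in the first inequality of \eqref{eq:jackson1}. The constants are therefore sharp for every $n$ and $d$.

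Next we show that an upper bound on the Hessian reverses \eqref{eq:main}.

\begin{thm}\label{thm:converse}
Assume $\nabla^2V\le\Lambda$. If $f\in L^2(\mu)$ and $\sum_nE_n(f)^2<\infty$, then $f\in\CW^1$ and
\begin{equation}\label{eq:converse}
  \|\nabla f\|^2\le\Lambda\sum_{n=1}^\infty E_n(f)^2 .
\end{equation}
\end{thm}

\begin{proof}
It suffices to treat polynomials $f$, since the inequality for polynomials shows that $S_nf$ is a Cauchy sequence in $\CW^1$ in
the general case. For polynomials $p,q$, let $u=e^{-t\Delta/2}p$ and $v=e^{-t\Delta/2}q$, and set
$m_t(p,q):=\la u,v\ra_t$. The heat equation for $e^{-V_t}$ gives
$\partial_tm_t(p,q)=\la\nabla u,\nabla v\ra_t$. By iteration, $\partial_t^km_t(p,p)=\|\nabla^ku\|_t^2$. Hence
$m_t(p,p)$ is a polynomial in $t$ of degree at most $\deg p$, which begins with $\|p\|^2+t\|\nabla p\|^2$.

Put $t(\tau)=(e^\tau-1)/\Lambda$, so that $\dot t=\ddot t$ and $\nabla^2V_t\le1/\dot t$ by \eqref{eq:hess}. Define
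$$
  F_\zeta:=\sum_je^{-j\zeta/2}\proj_jf,\qquad \Psi(\zeta):=m_{t(\tau)}(F_\zeta,F_\zeta),\qquad\zeta=\tau+i\sigma .
$$
Now take $u=e^{-t\Delta/2}F$ and $v=e^{-t\Delta/2}F'$. Computing as before and using \eqref{eq:bochner}, we find
$$
  (\partial_\tau^2+\partial_\sigma^2)\Psi=\|2v-\dot t\,L_tu\|_t^2+\dot t\,\|\nabla u\|_t^2-\dot t^2H_t(u)\ge0 .
$$
The function $\Psi$ is bounded and continuous for $\tau\ge0$, and it equals $\|f\|^2$ for $\tau=0$. Thus $\Psi\le\|f\|^2$, and
$$
  0\ge\partial_\tau\Psi(0)=\Lambda^{-1}\|\nabla f\|^2-\sum_jj\|\proj_jf\|^2 .
$$
By \eqref{eq:sumE}, this is \eqref{eq:converse}.
\end{proof}

Under both bounds, $\CW^1$ is characterized by best approximation, and the partial sums $S_nf$ approximate $f$ and its gradient
simultaneously.

\begin{cor}
Assume $0<\kappa\le\nabla^2V\le\Lambda$. For $f\in\CW^1$,
$$
  \|\nabla(f-S_nf)\|\le\sqrt{\Lambda/\kappa}\,\inf_{p\in\Pi_n}\|\nabla(f-p)\| .
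$$
For $f\in L^2(\mu)$, the inverse inequality
$\omega\big(f,(\Lambda n)^{-1/2}\big)^2\le\frac2n\sum_{k=1}^nE_k(f)^2$ holds.
\end{cor}

\begin{proof}
Apply \eqref{eq:converse} to $f-S_nf$ and \eqref{eq:main} to $f-p$. These functions have the same
components of degree greater than $n$, which gives the first assertion. For the second,
Proposition \ref{prop:K} gives $\omega(f,h)\le E_n(f)+h\|\nabla S_{n-1}f\|$. Now square, and use
\eqref{eq:converse} and \eqref{eq:sumE}.
\end{proof}

\section{Sobolev spaces and polynomial approximation on convex bodies}

In this section $\mu$ is a log-concave measure whose support has finite diameter $D$. The main example is
the normalized Lebesgue measure on a convex body. For fixed degree, estimates that are uniform over convex domains
were obtained by Verf\"urth \cite{Ve} and by Dekel and Leviatan \cite{DL}; their constants depend on the dimension. For
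growing degree, the theorem of Newman and Shapiro \cite{NS} approximates a $1$-Lipschitz function on the unit ball with
uniform error $O(d/n)$.

There is no strict convexity to exploit here, and the log-convexity in Proposition \ref{prop:KP} takes the place of Theorem \ref{thm:contraction}.

\begin{lem}\label{lem:decay}
Let $n\in\NN$, let $g\in L^2(\mu)$ be orthogonal to $\Pi_{n-1}$, and put $s=n^2t/(eD)^2$. Then
$$
  \|Q_tg\|_t^2\le\varphi_n(s)\|g\|^2,\qquad
  \varphi_n(s):=\begin{cases}e^{-s},&0<s\le n,\\ e^{-n}(n/s)^n,&s\ge n.\end{cases}
$$
Moreover, $\varphi_n(s)\le(m/(es))^m$ for $1\le m\le n$ and all $s>0$.
\end{lem}

\begin{proof}
By density we may assume that $g$ is a polynomial. For $s\ge n$, the number $a=D^2/t=n^2/(e^2s)$ is less than $n$. Therefore
$$
  \sum_{m\ge n}\frac{a^m}{m!}\le\Big(\frac an\Big)^n\sum_{m\ge0}\frac{n^m}{m!}=\Big(\frac{ea}n\Big)^n=\varphi_n(s),
$$
and Lemma \ref{lem:tail} applies. For $s\le n$, use log-convexity between $s=0$ and $s=n$.
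The last assertion follows from $e^{-x}\le(m/(ex))^m$, taken at $x=s$ if $s\le n$ and at $x=n$ otherwise.
\end{proof}

\begin{lem}\label{lem:dual}
For $f\in\CW^1$ and every polynomial $g$,
$$
  |\la f,g\ra|^2\le\|\nabla f\|^2\int_0^\infty\|Q_tg\|_t^2\,dt .
$$
\end{lem}

\begin{proof}
We may assume that $f\in\CA$ and that the integral is finite. Then $\|Q_tg\|_t\to0$ as $t\to\infty$, and \eqref{eq:KP} gives
$$
  \la f,g\ra=-\int_0^\infty\la L_tQ_tf,Q_tg\ra_t\,dt .
$$
The function $b(t)=b_t(f,f)$ is convex, so $0\le-b'(t)\le\|\nabla f\|^2$ by \eqref{eq:small-t}. Consequently,
$$
  \int_0^\infty\|L_tQ_tf\|_t^2\,dt\le\int_0^\infty b''(t)\,dt\le\|\nabla f\|^2 .
$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{thm}\label{thm:body}
Let $\mu$ be log-concave with support of diameter $D$. For $n\in\NN$,
\begin{equation}\label{eq:jackson2}
  E_n(f)\le\frac{3D}n\|\nabla f\|\quad(f\in\CW^1),\qquad
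  E_n(f)\le\sqrt2\,\omega\Big(f,\frac{3D}n\Big)\quad(f\in L^2(\mu)).
\end{equation}
Furthermore, for $f\in\CW^1$,
\begin{equation}\label{eq:squaresum}
  \sum_{j=1}^\infty j^2\|\proj_jf\|^2\le400\,D^2\|\nabla f\|^2 .
\end{equation}
\end{thm}

\begin{proof}
For $n=1$, apply Lemma \ref{lem:decay} and \eqref{eq:small-t} to $f-S_0f$, divide by $t$, and let $t\to0$. This gives
$E_1(f)\le eD\|\nabla f\|$. For $n\ge2$,
$$
  \int_0^\infty\varphi_n(s)\,ds=1+\frac{e^{-n}}{n-1}\le1+e^{-2}.
$$
Apply Lemma \ref{lem:dual} with $g=S_Jf-S_{n-1}f$, for which $\la f,g\ra=\|g\|^2$, and let $J\to\infty$. We obtain
$E_n(f)^2\le(e^2+1)D^2n^{-2}\|\nabla f\|^2$. This proves the first inequality in \eqref{eq:jackson2}. The second follows
from it by Proposition \ref{prop:K}.

For \eqref{eq:squaresum}, put $g=\sum_{j=2}^Jj^2\proj_jf$ and $A=\la f,g\ra=\sum_{j=2}^Jj^2\|\proj_jf\|^2$.
Write $g=\sum_{l\ge1}g_l$, where $g_l$ collects the degrees $2^l\le j<2^{l+1}$, and let $a_l=(eD)^24^{-l}$.
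Lemma \ref{lem:decay} with $m=2$ gives $\|Q_tg_l\|_t\le\min\{1,a_l/t\}\|g_l\|$. A direct calculation shows that
$$
  \int_0^\infty\min\{1,a_l/t\}\min\{1,a_k/t\}\,dt=\sqrt{a_la_k}\;2^{-|l-k|}\big(2+|l-k|\log4\big).
$$
Since $\sum_{i\in\ZZ}2^{-|i|}(2+|i|\log4)=6+4\log4<12$, Schur's test yields
$$
  \int_0^\infty\|Q_tg\|_t^2\,dt\le12\sum_la_l\|g_l\|^2\le48(eD)^2A .
$$
By Lemma \ref{lem:dual}, $A\le48(eD)^2\|\nabla f\|^2$. The term $j=1$ is at most $(eD)^2\|\nabla f\|^2$, and $49e^2<400$.
\end{proof}

\section{Higher order Sobolev spaces and indicator functions}

We now treat the two settings together. Put $\delta_n=(\kappa n)^{-1/2}$ if $\nabla^2V\ge\kappa>0$, and $\delta_n=3D/n$ if the
support of $\mu$ has diameter $D$. If both hypotheses hold, either choice may be used. For $g$ orthogonal to $\Pi_{n-1}$ and $1\le m\le n$,
\begin{equation}\label{eq:decay}
  \|Q_tg\|_t\le\min\big\{1,(m\delta_n^2/t)^{m/2}\big\}\|g\| .
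\end{equation}
In the second setting this follows from Lemma \ref{lem:decay}. In the first it follows from Theorem \ref{thm:contraction}, since
$(1+\kappa t)^n\ge(1+\kappa tn/m)^m$.

The first order estimates cannot simply be iterated, because polynomials that approximate the components of $\nabla f$ need not form a
gradient. Instead we approximate $f$ by polynomials of degree less than $r$ with respect to the conditional measures.

\begin{lem}\label{lem:local}
Let $g\in\CA$. For every polynomial $q$,
\begin{equation}\label{eq:leibniz}
  \int gq\,d\mu_{t,y}=\sum_{j\ge0}\frac{t^j}{j!}\,\nabla^jQ_tg(y)\cdot\int\nabla^jq\,d\mu_{t,y}.
\end{equation}
Moreover, for $s>0$ and $j\ge0$,
\begin{equation}\label{eq:deriv}
  \|\nabla^jQ_{2s}g\|_{2s}\le j!\,s^{-j/2}\|Q_sg\|_s .
\end{equation}
\end{lem}

\begin{proof}
The measure $\mu_{t,y+t\xi}$ is proportional to $e^{\xi\cdot x}\mu_{t,y}$. Hence
$$
  \int g(x)e^{\xi\cdot x}d\mu_{t,y}(x)=Q_tg(y+t\xi)\int e^{\xi\cdot x}d\mu_{t,y}(x).
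$$
Applying $q(\partial_\xi)$ at $\xi=0$ and using Leibniz's rule gives \eqref{eq:leibniz}.

Given a symmetric tensor $T$ of order $j$, choose $q\in\Pi_j$ with $\nabla^jq=T$ and $\int\nabla^iq\,d\mu_{t,y}=0$ for $i<j$.
These conditions form a triangular system for the coefficients of $q$. Using \eqref{eq:BL} $j$ times, we get
$\int q^2d\mu_{t,y}\le t^j|T|^2$. Thus \eqref{eq:leibniz} implies
$|\nabla^jQ_tg|^2\le(j!)^2t^{-j}Q_t(g^2)$, and therefore $\|\nabla^jQ_tg\|_t\le j!\,t^{-j/2}\|g\|$.
Apply this with $t=s$, with $\mu_s$ in place of $\mu$, and with $Q_sg$ in place of $g$. Since
$\EE[Q_sg(Y_s)\mid Y_{2s}]=Q_{2s}g(Y_{2s})$, the result is \eqref{eq:deriv}.
\end{proof}

\begin{thm}\label{thm:higher}
In either setting, if $r\in\NN$, $n\ge r$ and $f\in\CW^r$, then
$$
  E_n(f)\le c_r\,\delta_n^r\,\|\nabla^rf\| .
$$
\end{thm}

\begin{proof}
We may assume $f\in\CA$. For $n=r$, choose $p\in\Pi_{r-1}$ so that $\nabla^j(f-p)$ has mean zero for $j<r$, and apply the inequality
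$E_1(\cdot)\le\delta_1\|\nabla\cdot\|$ a total of $r$ times. Now let $n>r$ and $g=f-S_{n-1}f$, so that $\la f,g\ra=\|g\|^2$.

Let $\ell_t$ be the random polynomial in $\Pi_{r-1}$ determined by
$\int\nabla^j(f-\ell_t)\,d\mu_{t,Y_t}=0$ for $j<r$. Repeated use of \eqref{eq:BL} for $\mu_{t,y}$ shows that
\begin{equation}\label{eq:ell}
  \EE|\nabla^j(f-\ell_t)(X)|^2\le t^{r-j}\|\nabla^rf\|^2,\qquad 0\le j<r .
\end{equation}

Let $q\in\Pi_{r-1}$ be a random polynomial that depends only on $(Y_{2s},Y_{4s})$. Given this pair, $X$ has law
$\mu_{2s,Y_{2s}}$. Hence Lemma \ref{lem:local} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pair}
  |\EE\,g(X)q(X)|\le\|Q_sg\|_s\sum_{j<r}(4s)^{j/2}\big(\EE|\nabla^jq(X)|^2\big)^{1/2}.
\end{equation}

Put $I(s)=\EE\,g(X)\ell_{2s}(X)$. By \eqref{eq:ell}, $I(s)\to\la f,g\ra$ as $s\to0$. Taking $q=\ell_{2s}$ in \eqref{eq:pair}, we
get $I(s)=O(s^{r/2}\|Q_sg\|_s)$ as $s\to\infty$. This tends to $0$ by \eqref{eq:decay} with $m=r+1$.
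Taking $q=\ell_{2s}-\ell_{4s}$ and using \eqref{eq:ell}, we get
$$
  |I(s)-I(2s)|\le2r\,(4s)^{r/2}\|Q_sg\|_s\,\|\nabla^rf\| .
$$
Sum this over $s=2^i\delta_n^2$, $i\in\ZZ$, and apply \eqref{eq:decay} with $m=r+1$ once more. We conclude that
$$
  \|g\|^2\le c_r\,\delta_n^r\,\|g\|\,\|\nabla^rf\|\sum_{i\in\ZZ}\min\{2^{ir/2},2^{-i/2}\},
$$
and the series converges.
\end{proof}

The modulus $\omega$ also gives estimates for discontinuous functions. For a Borel set $A$, let
$\mu^+(A)=\liminf_{\varepsilon\to0}\mu(A_\varepsilon\setminus A)/\varepsilon$, where $A_\varepsilon$ is the
$\varepsilon$-neighborhood of $A$. The following corollary extends the Gaussian estimate of Klivans, O'Donnell and Servedio \cite{KOS}.

\begin{cor}
In either setting, $E_n(1_A)^2\le\sqrt{2\pi}\,\delta_n\,\mu^+(A)$ for all $n\in\NN$.
\end{cor}

\begin{proof}
The isoperimetric inequality of Bakry and Ledoux \cite{BaL} (see \cite{Bo} for nonsmooth potentials) implies that
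$\nu=\mu_{t,y}$ satisfies
$$
  \nu(A)(1-\nu(A))\le\sqrt{\pi t/2}\;\nu^+(A).
$$
Integrate against $d\mu_t(y)$ and apply Fatou's lemma along a sequence $\varepsilon\to0$ that realizes $\mu^+(A)$. By \eqref{eq:omega},
this gives $\omega(1_A,h)^2\le\sqrt{\pi/2}\,h\,\mu^+(A)$. Now use \eqref{eq:jackson1} or \eqref{eq:jackson2}.
\end{proof}

Finally, we show that the rates on convex bodies cannot be improved, and that log-concavity alone is not enough.

\medskip\noindent
{\it Example.} Let $\mu$ be uniform on $[0,a]\times[0,\varepsilon]^{d-1}$, whose diameter tends to $a$ as $\varepsilon\to0$. The span of
$\cos(\pi jx_1/a)$, $0\le j\le n$, contains a nonzero $f$ orthogonal to $1,x_1,\dots,x_1^{n-1}$, and hence to $\Pi_{n-1}$.
For this function, $E_n(f)=\|f\|\ge(a/(\pi n))^r\|\nabla^rf\|$. Thus the order $(D/n)^r$ in Theorem \ref{thm:higher} is optimal, and the best
constant in the first inequality of \eqref{eq:jackson2} lies between $1/\pi$ and $3$.

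Next let $d\mu=\frac12e^{-|x|}dx$ on $\RR$, and let $f_k(x)=e^{k/2}\psi(x-k)$ with a fixed nonzero
$\psi\in C_c^\infty(0,1)$. The norms $\|f_k\|$ and $\|f_k'\|$ do not depend on $k\in\NN$, while $f_k\to0$ weakly. Hence
$E_n(f_k)\to\|f_0\|$ as $k\to\infty$, for each $n$. So no inequality $E_n(f)\le\eta_n\|f'\|$ with $\eta_n\to0$ holds for
this weight, as is known; see \cite{Lu}.

\end{document}
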